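\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{coro}[theorem]{\bf Corollary}
\newtheorem{defn}{\bf Definition}[section]
\newtheorem{remark}{\bf Remark}[section]
\newenvironment{proof}{\noindent{\em Proof.}}{\quad\hfill$\Box$\vspace{2ex}}
\def\bR{\mathbb R}
\def\bQ{\mathbb Q}
\def\bP{\mathbb P}
\def\bk{\mathbf k}
\def\cO{\mathcal O}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\cD{\mathcal D}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\one{\mathbf 1}

\begin{document}
\title{\bf Rational Decay Exponents for Oscillatory Integral Operators with Polynomial Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

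\begin{abstract}
We study the $L^2$ decay of oscillatory integral operators with arbitrary real polynomial phases in $(n_X+n_Y)$ dimensions. We prove that the optimal decay exponent is rational whenever it is at most one, which is always the case if $\min(n_X,n_Y)\le 2$. The estimate holds at this exponent up to a power of the logarithm that depends only on the dimension. The same is true for the uniform exponent of a polynomial deformation. For phases of bounded degree only finitely many such exponents occur, and they are constant on semialgebraic sets.
\end{abstract}

\section{Introduction}

This paper is concerned with the optimal decay of degenerate oscillatory integral operators in several variables. Let $S(x,y,u)$ be a real polynomial in $x\in\bR^{n_X}$, $y\in\bR^{n_Y}$ and $u\in\bR^p$, and let
\begin{equation}\label{OIO}
T_{\lambda,u}f(x)=\int_{\bR^{n_Y}}e^{i\lambda S(x,y,u)}\varphi(x,y)f(y)\,dy,
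\end{equation}
where $\varphi$ is a smooth cut-off. The variable $u$ is a deformation parameter. For $p=0$ there is a single phase, and for $p>0$ we ask for estimates that are uniform in $u$.

The nondegenerate case is due to H\"ormander \cite{Hor}. In $(1+1)$ dimensions, Phong and Stein \cite{PS} computed the optimal $L^2$ exponent of every real-analytic phase from its Newton polygon. In particular this exponent is rational and is attained. Smooth phases were treated by Rychkov \cite{Ry} and Greenblatt \cite{Gr}, and $L^p$ estimates by Xiao \cite{Xiao}. Estimates uniform in the coefficients were obtained by Carbery--Christ--Wright \cite{CCW}, Phong--Stein--Sturm \cite{PSS} and Shi \cite{Shi}.

In higher dimensions, sharp results are available for special classes of phases. These include low order singularities of the canonical relation (see Greenleaf--Seeger \cite{GS}), homogeneous polynomials under nondegeneracy conditions (Tang \cite{Tang}, Greenleaf--Pramanik--Tang \cite{GPT}), and phases reducible to one dimension by rotations \cite{Shi}. Further classes in $(2+1)$ dimensions have recently been settled by Xu \cite{Xu}, Lang--Tang \cite{LT} and Cho--Lee--Yang \cite{CLY}. For scalar oscillatory integrals, resolution of singularities shows that the decay exponent is always rational and is attained up to a logarithm; see \cite{Mal}. To our knowledge, the corresponding statement for operators with general polynomial phases was open even in $(2+1)$ dimensions.

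Put $N=n_X+n_Y$ and $\cQ_\rho=[-\rho,\rho]^N$, where $0<\rho\le1/2$. Let $\cN_\lambda(\rho)$ be the supremum over $|u|\le\rho$ of the $L^2$ norm of (\ref{OIO}) with $\varphi=\one_{\cQ_\rho}$. Define
$$
\delta_*(S)=\sup\{\delta:\ \cN_\lambda(\rho)=O(\lambda^{-\delta})\text{ for some }\rho>0\},
\qquad \delta(S)=\min\{\delta_*(S),1\}.
$$
One always has $\delta_*(S)\le\frac12\min(n_X,n_Y)$. Hence $\delta(S)=\delta_*(S)$ if $\min(n_X,n_Y)\le2$. Our main result is the following.

\begin{theorem}\label{main}
For every real polynomial $S$, the number $\delta=\delta(S)$ is rational. Moreover, there are $\rho_0>0$ and a constant $\kappa$, the latter depending only on $N$, with the following properties.

{\rm(i)} If $\varphi$ is supported in $\cQ_{\rho_0}$, then
\begin{equation}\label{upper}
\sup_{|u|\le\rho_0}\|T_{\lambda,u}\|\le C_{S,\varphi}\,\lambda^{-\delta}(\log\lambda)^{\kappa},\qquad\lambda\ge2.
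\end{equation}

{\rm(ii)} Assume $\delta<1$ or $\min(n_X,n_Y)\le2$. If $\varphi(0)\ne0$, then for every $\rho>0$
$$
\limsup_{\lambda\to\infty}\ \lambda^{\delta}\sup_{|u|\le\rho}\|T_{\lambda,u}\|>0.
$$
\end{theorem}

The logarithm in (\ref{upper}) cannot be omitted in general; see Section \ref{secex}. The next theorem describes how the exponent depends on the phase.

\begin{theorem}\label{finite}
Fix $n_X$, $n_Y$, $p$ and $d$. On the space of real polynomials of degree at most $d$, the function $\delta(S)$ takes only finitely many values, and each of its level sets is semialgebraic.
\end{theorem}

The proof also identifies the exponent. When $\delta(S)<1$, it is the least exponent of the curved Knapp examples of Definition \ref{knapp} that occur arbitrarily near the origin. These examples take over the role of the Newton polygon.

\begin{remark}{\rm
We do not decide whether $\delta_*(S)$ is rational when it exceeds one, and we do not treat general real-analytic phases. The proof gives neither a closed formula for $\delta(S)$ nor the best value of $\kappa$.}
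\end{remark}

The proof has two parts. In Section \ref{secred} we show that, up to a power of $\log\lambda$, the norm is bounded by the size of a set on which $\lambda S(x,y)$ is nearly a sum $a(x)+b(y)$. This builds on the idea behind the stationary set method of Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ}, and on Yomdin's device \cite{Yom} of restoring low complexity by reparametrization. The sets obtained become more complicated as $\lambda$ grows, so this step says nothing about rationality. However, their parametrizations satisfy a fixed system of partial differential inequalities. In Section \ref{secalg} we show that such a system has a solution in Puiseux series as soon as it has one in a suitable limit. For one derivation, results of this kind are due to Scanlon \cite{Sca}; see also \cite{ADH,Hak}. We need $N$ derivations and give a direct proof, in which Kaplansky's treatment of pseudo-limits \cite{Kap} is used. The two parts are joined in Section \ref{secproof} by an ultraproduct, much as in the work of de Fernex--Musta\c t\u a \cite{dFM} on log canonical thresholds.

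Throughout, $\|T\|$ is the $L^2$ operator norm, $|E|$ is the Lebesgue measure of $E$, and $L=\log\lambda$. A constant $C$ without subscript depends only on $N$ and may change from line to line. Constants implicit in $\lesssim$ and $\approx$ are independent of $\lambda$.

\section{Preliminaries}

By expansion in a Fourier series, multiplying a kernel on $\cQ_\rho$ by a fixed smooth function increases the operator norm by at most a constant factor. Thus $\sup_{|u|\le\rho}\|T_{\lambda,u}\|\lesssim\cN_\lambda(\rho)$ if $\varphi$ is supported in $\cQ_\rho$, and the reverse inequality holds if $\varphi$ has no zero on $\cQ_\rho$. It is therefore enough to study $\cN_\lambda(\rho)$.

A semialgebraic set has {\em complexity} at most $\beta\ge2$ if it is a Boolean combination of sign conditions on polynomials whose degrees add up to at most $\beta$. The complexity of a function is that of its graph. We use the following standard facts in spaces of dimension at most $C$; see \cite[Chapters 11 and 14]{BPR} and \cite{Won}.

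\medskip
\noindent(S1) A set defined by a first order formula of bounded length from sets of complexity $\beta$ has complexity at most $\beta^C$.

\noindent(S2) Given $s$ polynomials of degree at most $D\ge2$, there is a cylindrical decomposition into at most $(sD)^C$ cells on which their signs are constant. Each cell has complexity at most $D^C$. This bound does not involve $s$, because a cell is delimited by boundedly many root functions.

\noindent(S3) If $E$ lies in the unit cube and has complexity $\beta$, then for $\epsilon\le1$ its $\epsilon$-neighborhood has measure at most $|E|+\beta^C\epsilon$.

\begin{lemma}\label{charts}
Let $Z\subset[-1,1]^q$, $q\le C$, have dimension at most $\mu$ and complexity $\beta$. Let $M\le C$ and let $\lambda$ be large. Then $Z$ is covered by the images of at most $(\beta L)^C$ maps $\theta_j:(0,1)^\mu\to Z$ with $\|\theta_j\|_{C^1}\le C$. Each $\theta_j$ is within $\lambda^{-M}$, in the $C^1$ norm, of a polynomial map of degree at most $CL$.
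\end{lemma}

\begin{proof}
By Binyamini--Novikov \cite[Theorem 1]{BN}, for every $r$ the set $Z$ is covered by at most $\beta^Cr^\mu$ maps $\theta:(0,1)^\mu\to Z$ whose components satisfy $|\partial^\alpha\theta|\le2\alpha!$ for $|\alpha|\le r$. Take $r=\lceil ML\rceil$ and cover $(0,1)^\mu$ by boundedly many cubes of side $1/4$. On each of them, the Taylor polynomial at the center approximates $\theta$ in $C^1$ with error at most $r^C8^{-r}$. Now rescale these cubes.
\end{proof}

For a map $\Phi=(\Phi_X,\Phi_Y)$ from $\bR^N$ to $\bR^{n_X}\times\bR^{n_Y}$, we write
$$
J=\det D\Phi,\qquad \omega_X=d\Phi_1\wedge\cdots\wedge d\Phi_{n_X},\qquad\omega_Y=d\Phi_{n_X+1}\wedge\cdots\wedge d\Phi_N .
$$
A {\em Puiseux sum} on a closed cube $I\subset\bR^N$ is a finite sum $\sum_j\lambda^{-j}\phi_j(t)$, where $j\in\bQ$ and $\phi_j$ is real-analytic near $I$.

\begin{defn}\label{knapp}{\rm
A {\em Knapp family} in $\cQ_\rho$ consists of Puiseux sums $\Phi,A,B,u$ on a cube $I$, with $A,B$ scalar and $u$ independent of $t$. We require that, for large $\lambda$ and uniformly on $I$, we have $\Phi\in\cQ_\rho$, $|u|\le\rho$ and
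\begin{gather*}
|S(\Phi,u)-A-B|\lesssim\lambda^{-1},\qquad|dA\wedge\omega_X|+|dB\wedge\omega_Y|\lesssim\lambda^{-w-1},\\
|J|\approx\lambda^{-w},\qquad|\omega_X|\lesssim\lambda^{-w_X},\qquad|\omega_Y|\lesssim\lambda^{-w_Y}
\end{gather*}
with rational $w,w_X,w_Y$. Its {\em exponent} is $w-(w_X+w_Y)/2$.}
\end{defn}

\begin{lemma}\label{lower}
If there is a Knapp family of exponent $\delta'$ in $\cQ_\rho$, then
$\int_0^1\cN_{s\lambda}(\rho)\,ds\gtrsim\lambda^{-\delta'}$ for large $\lambda$. If $\delta'<1$, it follows that $\limsup\lambda^{\delta'}\cN_\lambda(\rho)>0$.
\end{lemma}

\begin{proof}
The family is definable in the o-minimal structure $\bR_{\rm an}$; see \cite{vdDM}. So definable sections exist, and in definable families the number of components and the $k$-dimensional volume of $k$-dimensional subsets of $I$ are uniformly bounded. Put $E=\Phi_X(I)$ and $F=\Phi_Y(I)$. The area formula gives $|\Phi(I)|\gtrsim\lambda^{-w}$. Applied to sections of $\Phi_X$ and $\Phi_Y$, it gives $|E|\lesssim\lambda^{-w_X}$ and $|F|\lesssim\lambda^{-w_Y}$.

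Since $\Phi$ is a bounded Puiseux sum, $D\Phi$ is bounded, and so $|\omega_X|\gtrsim|J|$. The gradient of $A$ along the fibers of $\Phi_X$ has length $|dA\wedge\omega_X|/|\omega_X|\lesssim\lambda^{-1}$. The image of a fiber under $A$ is the image of a definable curve in that fiber. It therefore consists of $O(1)$ intervals of length $O(\lambda^{-1})$. Hence there are $O(1)$ definable functions $a_i$ on $E$ such that each value $\lambda A(t)$ is within $O(1)$ of some $a_i(\Phi_X(t))$. The same holds for $B$. By pigeonholing, we find $a,b$ such that
\begin{equation}\label{Wlow}
W=\{(x,y)\in E\times F:|\lambda S-a(x)-b(y)|\le1\}
\quad\text{satisfies}\quad |W|\gtrsim\lambda^{-\delta'}(|E||F|)^{1/2}.
\end{equation}
Now we average as in \cite{CCW}. Choose $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and with bounded Fourier transform supported in $[-1,1]$. Then
\begin{equation}\label{average}
|W|\le\iint_{E\times F}\psi(\lambda S-a-b)\,dx\,dy\le C(|E||F|)^{1/2}\int_0^1\cN_{s\lambda}(\rho)\,ds.
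\end{equation}
This proves the first assertion, and shows that $\delta'\ge0$. If $\delta'<1$ and $\cN_\lambda(\rho)=o(\lambda^{-\delta'})$, the last integral would be $o(\lambda^{-\delta'})$.
\end{proof}

From now on, differential rings have $N$ commuting derivations $\partial_1,\dots,\partial_N$. The next lemma turns algebraic solutions into analytic ones. Its first part is classical; see \cite{Kol}.

\begin{lemma}\label{analytic}
Let $R$ be a differential domain generated over $\bQ$ by finitely many elements and their derivatives. Let $R_k$ be the subalgebra generated by the derivatives of order at most $k$, and let $0\ne h_0\in R$. For all large $k$ there is a nonzero multiple $h\in R_k$ of $h_0$ with the following property. Every homomorphism $\xi:R_k\to\bR$ with $\xi(h)\neq0$ is the value at $t=0$ of a differential homomorphism from $R$ to the convergent power series in $t\in\bR^N$.
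\end{lemma}

\begin{proof}
Rank the derivatives of the generators by total order, and then lexicographically. Call a derivative $z$ {\em principal} if it is algebraic over the preceding ones. Let $P$ be its minimal polynomial, with denominators cleared, and let $s=\partial P/\partial z\ne0$. Differentiating $P=0$ expresses $s\,\partial^\alpha z$, for $\alpha\neq0$, as a polynomial in derivatives preceding $\partial^\alpha z$. By Dickson's lemma, all principal derivatives are derivatives of finitely many of them. Let $k$ be at least the orders of these, and so large that $h_0\in R_k$. Let $h$ be the product of $h_0$, the corresponding $s$, and an element that makes $R_k[1/h]$ smooth.

Consider the relations of order at most $k$ as a system of differential equations on the set $h\ne0$. Its $l$-th prolongation expresses the principal derivatives of orders $k+1,\dots,k+l$ through the others. The non-principal derivatives of these orders are algebraically independent over $R_k$. Hence this prolongation generates all relations of order at most $k+l$, and it is an affine bundle over the previous one. The system is thus analytic and formally integrable. By the Cartan--K\"ahler theorem in the form of Goldschmidt \cite[Theorem 9.1]{Gol}, it has an analytic solution through each of its points. Such a solution satisfies all relations of $R$.
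\end{proof}

\section{Reduction to Sublevel Sets}\label{secred}

In this section we fix $\rho$ and $u$ with $|u|\le\rho$, and $T$ is the operator with kernel $e^{i\lambda S}\one_{\cQ_\rho}$. The parameter $\lambda$ is large in terms of $S$ and $\rho$. All functions called $a$ or $b$ are real.

\begin{prop}\label{sublevel}
Assume $\|T\|\ge2\lambda^{-2}$. Then there are sets $E,F$ of positive measure with $E\times F\subset\cQ_\rho$, and functions $a$ on $E$ and $b$ on $F$ of complexity at most $L^C$ and bounded by $2\lambda^2$, such that
$$
W=\{(x,y)\in E\times F:|\lambda S-a(x)-b(y)|\le N\}
\quad\text{satisfies}\quad|W|\ge L^{-C}\|T\|\,(|E||F|)^{1/2}.
$$
\end{prop}

We need two lemmas. The first writes a one-dimensional oscillatory integral as a superposition of pure exponentials.

\begin{lemma}\label{onevar}
Let $\phi(z,y)$ be a bounded real function of complexity $\beta$ on a set $\Omega\subset\bR^q\times[-\frac12,\frac12]$, $q\le N$. Then
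$$
\int e^{i\phi(z,y)}\one_\Omega(z,y)\,dy=\int s_\zeta\,e^{i\phi_\zeta(z)}\one_{\Omega_\zeta}(z)\,d\mu(\zeta)+O(\beta^C\lambda^{-10}),
$$
where $\mu$ is a complex measure of total variation at most $(\beta L)^C$ and $0<s_\zeta\le1$. The functions $\phi_\zeta$ on $\Omega_\zeta$ have complexity at most $\beta^C$ and are bounded by $\sup|\phi|$. For $z\in\Omega_\zeta$,
\begin{equation}\label{flat}
|\{y:(z,y)\in\Omega,\ |\phi(z,y)-\phi_\zeta(z)|\le1\}|\ge s_\zeta.
\end{equation}
\end{lemma}

\begin{proof}
By (S1) and (S2) we may assume that the fibers of $\Omega$ are intervals $(y_-,y_+)$ on which $\phi$ is $C^2$ in $y$, and that $\phi_y$ and $\phi_{yy}$ have fixed signs, possibly zero. After a reflection, $|\phi_y|$ is nondecreasing. Extend $\phi$ to the endpoints by continuity. Let $y_*$ be the largest $y\le y_+$ with $|\phi(y)-\phi(y_-)|\le1$, and put $\ell=y_*-y_-$. Then
$$
\int_{y_-}^{y_*}e^{i\phi}dy=\int_0^1\!\!\int_0^1\one_{\{s<\ell\}}\,e^{i\phi(y_-+\theta\ell)}\,d\theta\,ds.
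$$
If $y_*<y_+$, then $\ell\,|\phi_y(y_*)|\ge1$. Let $(y_*,y_s)$ be the part of $(y_*,y_+)$ on which $|\phi_y|<1/s$. Writing $1=|\phi_y|\int_0^1\one_{\{s<1/|\phi_y|\}}ds$, we obtain
$$
\int_{y_*}^{y_+}e^{i\phi}dy=\pm i\int_0^1\one_{\{y_s>y_*\}}\big(e^{i\phi(y_s)}-e^{i\phi(y_*)}\big)\,ds.
$$
In the first formula, (\ref{flat}) holds with $s_\zeta=s$ because $s<\ell$. In the second, $y_s>y_*$ implies $s<\ell$ and $|\phi_y|\le1/s$ on $(y_-,y_s)$. So $\phi$ varies by at most $1$ on the intervals of length $s$ ending at $y_*$ and at $y_s$, and (\ref{flat}) holds again. Finally, discard $s<\lambda^{-10}$ and write $ds=s\cdot ds/s$.
\end{proof}

An {\em atom} is a function $|F|^{-1/2}e^{ib}\one_F$ on one of the two factors of $\cQ_\rho$, where $|b|\le\lambda^2$ and $b:F\to\bR$ has complexity at most $L^{C_0}$. Here $C_0=C_0(N)$ is fixed by the next lemma. For a unit vector $h$ in $L^2$, let $U(h)$ be the supremum of $|\langle f,h\rangle|$ over all atoms $f$.

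\begin{lemma}\label{reset}
If $C_0$ is large enough, the following holds for every $\beta$. Let $a$ be a function of complexity $\beta$ on a subset $E$ of a factor of $\cQ_\rho$, with $|a|\le\frac32\lambda^2$. Then
$$
|\langle e^{ia}\one_E,h\rangle|\le(\beta L)^C\big(U(h)|E|^{1/2}+\lambda^{-10}\big).
$$
\end{lemma}

\begin{proof}
Put $\epsilon=\lambda^{-60}$. Apply Lemma \ref{charts} with $M=60$ to the graph of $a/(2\lambda^2)$, and write the polynomial maps as $(\xi_j,\eta_j)$ on the closed unit cube. Let $E_j$ be the set of points $x$ of the factor within distance $\epsilon$ of the image of $\xi_j$, and put
$$
a_j(x)=2\lambda^2\min\{\eta_j(t):|\xi_j(t)-x|\le\epsilon\},\qquad x\in E_j.
$$
These functions have complexity at most $L^C$, whatever $\beta$ is, and $|a_j|\le2\lambda^2$. The sets $E_j$ cover $E$ and lie in its $2\epsilon$-neighborhood.

Let $\Xi$ consist of the boundary of $E$ and the interior points at which $a$ is not locally $C^1$ or $|\nabla a|>\epsilon^{-1/2}$. On each line parallel to an axis, $a$ has at most $\beta^C$ monotone pieces. Hence $\int_E|\nabla a|\le\beta^C\lambda^2$. By (S3), the $3\epsilon$-neighborhood of $\Xi$ has measure at most $\beta^C\lambda^{-28}$. If $x\in E_j$ is outside this neighborhood, then the ball of radius $3\epsilon$ about $x$ lies in $E$, and $|a_j(x)-a(x)|\le2\lambda^2\epsilon+3\epsilon^{1/2}$.

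By (S2), the union of the $E_j$ can be partitioned into at most $(\beta L)^C$ cells, each of complexity at most $L^C$ and contained in some $E_j$. On each cell replace $a$ by the corresponding $a_j$. This changes $e^{ia}\one_E$ by at most $\beta^C\lambda^{-14}$ in $L^2$. Split each cell according to the sign of $a_j$, and subtract the constant $\pm\lambda^2$ from $a_j$. Every piece is then a multiple of an atom, with coefficient at most $(|E|+\beta^C\epsilon)^{1/2}$.
\end{proof}

\noindent{\em Proof of Proposition \ref{sublevel}.}
Let $\mathcal K$ be the supremum of $|W|/(|E||F|)^{1/2}$ over all data as in the proposition of complexity at most $L^{C_1}$, where $C_1=C_1(N)$ is large. Let $f=|F|^{-1/2}e^{ib}\one_F$ be an atom. Applying Lemma \ref{onevar} to each of the $n_Y$ variables in turn, we get
$$
Tf=|F|^{-1/2}\Big(\int s_\zeta\,e^{ia_\zeta}\one_{E_\zeta}\,d\mu(\zeta)+O(L^C\lambda^{-10})\Big).
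$$
Here $\mu$ has total variation at most $L^C$, and $a_\zeta$ has complexity at most $L^{C_1}$ and is bounded by $\frac32\lambda^2$. By (\ref{flat}) and Fubini's theorem, for each $x\in E_\zeta$ the set of $y\in F$ with $|\lambda S+b(y)-a_\zeta(x)|\le n_Y$ has measure at least $s_\zeta$. Thus $s_\zeta|E_\zeta|^{1/2}\le\mathcal K|F|^{1/2}$. Lemma \ref{reset} now gives, for each unit vector $h'$,
\begin{equation}\label{onestep}
|\langle Tf,h'\rangle|\le L^C\mathcal K\,U(h')+\lambda^{-4},
\end{equation}
provided $|F|^{1/2}\ge\lambda^{-4}$. For smaller $F$, (\ref{onestep}) follows from $\|Tf\|_2\le|F|^{1/2}$. The same inequality holds for $T^*$.

Since $T$ is compact, there are unit vectors $h,h'$ with $Th=\|T\|h'$ and $T^*h'=\|T\|h$. By symmetry we may assume $U(h)\ge U(h')$. Taking the supremum over $f$ in (\ref{onestep}) yields
$$
\|T\|\,U(h)\le L^C\mathcal K\,U(h)+\lambda^{-4}.
$$
For each $x$, the function $e^{-i\lambda S(x,\cdot)}$ is a multiple of an atom with coefficient at most one. So $|Th(x)|\le U(h)$, and hence $U(h)\ge\|T\|\ge2\lambda^{-2}$. It follows that $\|T\|\le 2L^C\mathcal K$.
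\hfill$\Box$\vspace{2ex}

We next express this conclusion by differential inequalities.

\begin{prop}\label{box}
Assume $\|T\|\ge2\lambda^{-2}$. Then there are polynomial maps $\Phi,A,B$ on $\bR^N$ of degree at most $CL$, and a cube $I'\subset[0,1]^N$ with $|I'|\ge L^{-C}$, such that on $I'$ we have $\Phi\in[-2\rho,2\rho]^N$ and
\begin{gather*}
|S(\Phi,u)-A-B|\le C\lambda^{-1},\qquad|dA\wedge\omega_X|+|dB\wedge\omega_Y|\le\lambda^{-10},\\
|J|\ge\lambda^{-6},\qquad|J|\ge L^{-C}\|T\|\,(|\omega_X||\omega_Y|)^{1/2}.
\end{gather*}
\end{prop}

\begin{proof}
Take $E,F,a,b,W$ from Proposition \ref{sublevel}. Since $|W|\le|E||F|$, each of $|W|$, $|E|$ and $|F|$ is at least $\lambda^{-5}$. Apply Lemma \ref{charts} with $M=15$ to the set of points
$$
\big(x,\ y,\ a(x)/(2\lambda^2),\ b(y)/(2\lambda^2)\big),\qquad(x,y)\in W.
$$
Choose a chart whose image projects onto a subset of $W$ of measure at least $L^{-C}|W|$. Multiply the last two components of the chart and of its polynomial approximation by $2\lambda$, and call the latter $(\Phi,A,B)$.

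For the chart itself, $|S-A-B|\le N/\lambda$. Also $dA\wedge\omega_X=0$ for the chart, because $(\Phi_X,A)$ takes values in a semialgebraic set of dimension $n_X$. The same holds for $B$. This gives the first two estimates for the approximation. The area formula gives $\sup|J|\ge L^{-C}|W|$ on $[0,1]^N$.

Each coefficient of $\omega_X$ is the Jacobian of $\Phi_X$ on the slices parallel to some $n_X$ coordinate axes. By (S3), the image of $\Phi_X$ has measure at most $2|E|$. So B\'ezout's theorem and the area formula give $\int|\omega_X|\le L^C|E|$. By Markov's inequality, a polynomial of degree at most $CL$ is at least half its supremum, in absolute value, on a subcube of measure $L^{-C}$. Hence $\sup|\omega_X|\le L^C|E|$, and likewise $\sup|\omega_Y|\le L^C|F|$. Take $I'$ to be such a subcube for $J$.
\end{proof}

\section{Differential Inequalities and Puiseux Series}\label{secalg}

For a differential field $K$ and unknowns $Y=(Y_1,\dots,Y_m)$, let $K\{Y\}$ be the ring of differential polynomials. Let $K\langle y\rangle$ be the differential field generated by a tuple $y$. We write $D_K=K[\partial_1,\dots,\partial_N]$, and $\cL_K$ for the left $D_K$-module of linear forms in the derivatives $\partial^\alpha Y_i$. If $V$ is a rational function of these derivatives, $dV(y)\in\cL$ is its differential at $y$. Note that $d(\partial_lV)(y)=\partial_l(dV(y))$.

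\begin{defn}{\rm
A {\em monotone field} is an ordered differential field $K$ with a valuation $v:K^\times\to\Gamma$, where $\Gamma\neq0$ is a divisible ordered abelian group, such that the valuation ring $\cO_K$ is convex and $v(\partial_lf)\ge v(f)$ for all $f$ and $l$.}
\end{defn}

No relation between the ordering and the derivations is assumed. The residue field is again an ordered differential field, and $\bar f$ denotes the residue of $f$. The valuation of a tuple or of a form is the minimum over its entries or coefficients. For a differential field $\bk$, let $\bP(\bk)=\bigcup_q\bk((\tau^{1/q}))$, with $\partial_l\tau=0$ and $v(\tau)=1$.

\begin{theorem}\label{transfer}
Let $K$ be a monotone field and $\bk_0\subset\cO_K$ a field of constants. Let $\phi\in K^m$, and suppose that $v(P_i(\phi))\ge\gamma_i$ for finitely many $P_i\in\bk_0\{Y\}$ and $\gamma_i\in\Gamma$. Then there is a finite set $\Gamma_0$ of positive elements of $\Gamma$ with the following property. For every $\bQ$-linear map $\chi:\Gamma\to\bQ$ that is positive on $\Gamma_0$, there are an ordered differential extension $\bk$ of the residue field of $K$ and $y\in\bP(\bk)^m$ such that
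$$
v(P_i(y))\ge\chi(\gamma_i)\quad\text{for all }i.
$$
Equality holds if $v(P_i(\phi))=\gamma_i$. If $\gamma_i=0$, then $P_i(y)$ and $P_i(\phi)$ have the same residue.
\end{theorem}

We begin by enlarging $K$. Form the group algebra with basis $\pi^\gamma$, $\gamma\in\Gamma$, and put
$$
\partial_l\pi^\gamma=0,\qquad v\Big(\sum f_\gamma\pi^\gamma\Big)=\min_\gamma\,(v(f_\gamma)+\gamma).
$$
Give such a sum the sign of $f_\gamma$ for the largest $\gamma$ attaining the minimum. The fraction field is a monotone field. Next adjoin, for every $r\in\Gamma$, an $m$-tuple $g_r$ of differential indeterminates, with the Gauss valuation in all their derivatives. Call the resulting field $K^*$. Its residue field $\bk^*$ is a purely transcendental extension of the previous one, and we extend the ordering to it. Put $K_0=\bk_0(\pi^\gamma:\gamma\in\Gamma)$.

\begin{defn}{\rm
Let $\Sigma\subset K^*$ be finite. A {\em $\chi$-realization} of $\Sigma$ is a differential $\bk_0$-algebra homomorphism $\sigma$ from the differential algebra generated by $\Sigma$ into $\bP(\bk)$, for some ordered differential extension $\bk$ of $\bk^*$, such that:

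(i) $\sigma(\pi^\gamma)=\tau^{\chi(\gamma)}$ whenever $\pi^\gamma\in\Sigma$;

(ii) if $f\in\Sigma$ and $v(f)\ge0$, then $v(\sigma f)\ge0$ and $\sigma f$ has residue $\bar f$.

\noindent We call $\Sigma$ {\em realizable} if it has a $\chi$-realization for all $\chi$ that are positive on some fixed finite set of positive elements. A differential field $K'$ with $K_0\subset K'\subset K^*$ is {\em good} if all its finite subsets are realizable.}
\end{defn}

The field $K_0$ is good. Indeed, its elements are quotients of finite sums $\sum c_\gamma\pi^\gamma$, and the substitution $\pi^\gamma\mapsto\tau^{\chi(\gamma)}$ works as soon as $\chi$ preserves the order of the finitely many exponents involved. We shall enlarge $K_0$, keeping it good, until it approximates $\phi$ arbitrarily well.

\begin{lemma}\label{linear}
Let $\mathsf E$ be a valued differential field with $v(\partial_lf)\ge v(f)$, and let $\cJ\subset\cL_{\mathsf E}$ be a $D_{\mathsf E}$-submodule. Let $\cJ_k$ be the set of forms in $\cJ$ of order at most $k$ with coefficients in $\cO_{\mathsf E}$. There is a $k_0$ such that every basis $(\ell_i)$ of $\cJ_{k_0}$ has the following properties.

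{\rm(a)} For $k\ge k_0$, some of the forms $\partial^\alpha\ell_i$, $|\alpha|\le k-k_0$, make up a basis of $\cJ_k$, and their residues are linearly independent.

{\rm(b)} There are finitely many relations $\sum_iM_{ji}\ell_i=0$, where the differential operators $M_{ji}$ have coefficients in $\cO_{\mathsf E}$, whose residues generate all differential linear relations among the $\bar\ell_i$.
\end{lemma}

\begin{proof}
Each $\cJ_k$ is a direct summand of a free $\cO_{\mathsf E}$-module of finite rank. The reductions $\bar\cJ_k$ form a graded submodule of a finitely generated module over the Rees ring of the ring of differential operators over the residue field. That Rees ring is Noetherian. Hence $\bar\cJ_{k+1}=\bar\cJ_k+\sum_l\partial_l\bar\cJ_k$ for $k\ge k_0$, and (a) follows from Nakayama's lemma.

The relations among the $\bar\ell_i$ form a finitely generated module. Lift a generator to operators $M_i$. Then $\sum M_i\ell_i$ lies in some $\cJ_k$ and has positive valuation. By (a), it is a combination of the $\partial^\alpha\ell_i$ with coefficients of positive valuation. Subtracting this combination proves (b).
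\end{proof}

The next lemma is a form of Newton's method.

\begin{lemma}\label{lifting}
Let $K'$ be good. Let $\psi\in(K^*)^m$ satisfy $v(\psi)\ge0$ and no nontrivial differential polynomial equation over $K'$. Let $\cB$ be the ring of quotients $P_1/P_2$ with $P_1,P_2\in\cO_{K'}\{Y\}$ and $v(P_2(\psi))=0$. Let $r>0$, and let finitely many $G_i\in\cB$ satisfy $v(G_i(\psi))\ge r$. Assume that there are finitely many relations
\begin{equation}\label{syz}
\sum_iM_{ji}G_i=\pi^rH_j,\qquad H_j\in\cB,
\end{equation}
where the operators $M_{ji}$ have coefficients in $\cB$ and their residues $\bar M_{ji}$ at $\psi$ generate all relations among the residues $\bar\ell_i$ of $dG_i(\psi)$.

Let $\mathcal C$ be the ring generated by $\cB$ and all $\pi^{-r}\partial^\alpha G_i$. Then every finite set $\Sigma$ of elements $c\,V_1(\psi)/V_2(\psi)$, with $c\in K'$, $V_1,V_2\in\mathcal C$ and $v(V_1(\psi))=v(V_2(\psi))=0$, is realizable.
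\end{lemma}

\begin{proof}
Let $z_i\in\bk^*$ be the residue of $\pi^{-r}G_i(\psi)$. By (\ref{syz}), $\sum_i\bar M_{ji}z_i$ is the residue of $H_j(\psi)$.

Only finitely many elements of $\cB$ occur in (\ref{syz}) and in the description of $\Sigma$. Let $\Sigma'\subset K'$ consist of the coefficients of their numerators and denominators, the factors $c$, the elements $\pi^{\pm r}$, and $\Sigma\cap K'$. Let $\sigma$ be a $\chi$-realization of $\Sigma'$. It takes values in a single field $\bk((\tau^{1/q}))$, and $\nu=\chi(r)>0$. Let $V$ be one of these elements of $\cB$ or a derivative of one, and let $V^\sigma$ be obtained by applying $\sigma$ to its coefficients. If a series $y$ has residue $\bar\psi$, then $V^\sigma(y)$ and $V(\psi)$ have the same residue.

Start with $y=\bar\psi$ and put $e_i=G_i^\sigma(y)-\tau^\nu z_i$. Then $v(e)>0$, and
$$
\sum_iM_{ji}^\sigma(y)\,e_i=\tau^\nu\Big(H_j^\sigma(y)-\sum_iM_{ji}^\sigma(y)\,z_i\Big)
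$$
has valuation greater than $\nu$. Suppose that $e$ has leading term $\tau^se'$ with $s\le\nu$. Then $\sum_i\bar M_{ji}e_i'=0$ for all $j$. So $e'$ satisfies every relation among the $\bar\ell_i$ over $\bk$.

We claim that the system $\bar\ell_i(w)=e_i'$ has a solution in an ordered differential extension of $\bk$. The assignment $\bar\ell_i\mapsto e_i'$ defines a $D_\bk$-linear map on the module generated by the $\bar\ell_i$. Extend it to a $\bk$-linear functional $\Lambda$ on $\cL_\bk$. Embed $\bk$ in $\bk[[t_1,\dots,t_N]]$, with the derivations $\partial/\partial t_l$, by $f\mapsto\sum\partial^\alpha f\,t^\alpha/\alpha!$. Then $w_n=\sum\Lambda(\partial^\alpha Y_n)t^\alpha/\alpha!$, $1\le n\le m$, is a solution. The fraction field of this ring is ordered by the sign of the lexicographically first coefficient. This proves the claim.

Replacing $y$ by $y-\tau^sw$ increases $v(e)$ by at least $1/q$. After finitely many steps we have $v(e)>\nu$, so that $\tau^{-\nu}\partial^\alpha G_i^\sigma(y)$ has residue $\partial^\alpha z_i$. Extend $\sigma$ by $\psi\mapsto y$, which is possible because $\psi$ satisfies no equation over $K'$. All the $V_1(\psi)$ and $V_2(\psi)$ are then mapped to series with the correct nonzero residues. Hence $\sigma$ extends to a $\chi$-realization of $\Sigma$.
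\end{proof}

The main step is the following.

\begin{lemma}\label{step}
Let $K'$ be good and $\phi\in(K^*)^m$. Put
$$
\cD=\{\gamma\in\Gamma:\ v(\phi-a)\ge\gamma\text{ for some }a\in(K')^m\},
$$
and assume $\cD\ne\Gamma$. Then there is an $r\notin\cD$ such that $K'\langle\phi+\pi^rg\rangle$ is good for every tuple $g$ with $v(g)\geq0$ whose derivatives have algebraically independent residues over the residue field of $K'\langle\phi\rangle$.
\end{lemma}

\begin{proof}
Let $\Delta=\{\vartheta\in\Gamma:\vartheta+\cD=\cD\}$. This is a proper convex subgroup. We write $\gamma\gg\gamma'$ if $\gamma-\gamma'$ exceeds every element of $\Delta$. By the definition of $\Delta$,
\begin{equation}\label{thin}
\text{for each $\epsilon\gg0$ there is an $\eta\in\cD$ with $\eta+\epsilon\notin\cD$.}
\end{equation}
Let $\dot\cO$ be the valuation ring of all $f\in K'$ such that $v(f)\geq\vartheta$ for some $\vartheta\in\Delta$. Its maximal ideal is $\dot{\mathfrak m}=\{f:v(f)\gg0\}$. Write $\psi=\phi+\pi^rg$.

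We shall construct $r\notin\cD$ and functions $G_i$ with $v(G_i(\phi))\ge r$ such that the following holds. Given finitely many nonzero $P\in K'\{Y\}$, there is a substitution
\begin{equation}\label{subst}
Y=a+\pi^\eta Y',\qquad a\in(K')^m,\quad\eta\in\cD,\quad v(\phi-a)\ge\eta,
\end{equation}
with two properties.

\medskip
\noindent(A) The hypotheses of Lemma \ref{lifting} hold, in the variables $Y'$, for $\pi^{-\eta}(\psi-a)$, $\pi^{-\eta}G_i$ and $r-\eta$. We denote its rings by $\cB$ and $\mathcal C$.

\noindent(B) Each given $P$ is a finite sum
$$
P=\sum_\beta c_\beta\,U_\beta\,(\pi^{-r}Q)^\beta,\qquad c_\beta\in K',\quad U_\beta\in\cB,
$$
in which $U_\beta$ is a unit of $\cB$ whenever $v(c_\beta)$ is minimal. Here $Q$ is a tuple of derivatives of the $G_i$, and the forms $dQ(\phi)$ have linearly independent residues.
\medskip

This will prove the lemma. Indeed, by (A), $\pi^{-r}Q(\psi)$ has the same residue as $\pi^{-r}Q(\phi)+dQ(\phi)(g)$. These residues are algebraically independent over the residue field of $K'\langle\phi\rangle$, which contains the residues of the $U_\beta(\psi)$. So no cancellation occurs in (B), and $P=cV$ with $c\in K'$, $V\in\mathcal C$ and $v(V(\psi))=0$. Hence Lemma \ref{lifting} applies to any finite subset of $K'\langle\psi\rangle$.

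\medskip
\noindent{\bf Case (i). $\cD$ has a largest coset modulo $\Delta$.}

After a substitution of the form (\ref{subst}), we may assume that this coset is $\Delta$ and that $v(\phi)\ge0$. Then $r\notin\cD$ means $r\gg0$.

Let $\cA$ be the local ring of quotients $P_1/P_2$ with $P_1,P_2\in\dot\cO\{Y\}$ and $v(P_2(\phi))\in\Delta$. Its maximal ideal is $\mathfrak M=\{V:v(V(\phi))\gg0\}$. The field $\mathsf E=\cA/\mathfrak M$ inherits the derivations and a valuation with values in $\Delta$, as in Lemma \ref{linear}. Let $\cA_k$ and $\mathsf E_k$ be defined in the same way using only derivatives of order at most $k$. The local ring $\cA_k/\dot{\mathfrak m}\cA_k$ is a localization of a polynomial ring over a field, so it is regular. Let $\mathfrak n_k$ be its maximal ideal.

Let $\cJ\subset\cL_{\mathsf E}$ be the $D_{\mathsf E}$-module of the classes of $dV(\phi)$, $V\in\mathfrak M$. In characteristic zero, $d$ identifies $\mathsf E\otimes_{\mathsf E_k}\mathfrak n_k/\mathfrak n_k^2$ with the forms of order at most $k$ in $\cJ$. This follows from the conormal sequence and the injectivity of $\mathsf E\otimes\Omega_{\mathsf E_k}\to\Omega_{\mathsf E}$, where differentials are taken over $\dot\cO/\dot{\mathfrak m}$. So in Lemma \ref{linear} we may take $\ell_i$ to be the class of $dG_i(\phi)$, with $G_i\in\mathfrak M\cap\cA_{k_0}$. For each $k\ge k_0$, part (a) of that lemma gives a tuple $Q$ of derivatives of the $G_i$ which lies in $\cA_k$ and is a regular system of parameters modulo $\dot{\mathfrak m}$.

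Lift the operators in part (b) to operators $M_{ji}$ with coefficients in $\cA$. The element $\sum_iM_{ji}G_i$ of $\mathfrak M$ has zero differential, so it lies in $(Q)^2+\dot{\mathfrak m}\cA$ for large $k$. After changing the coefficients of $M_{ji}$ by elements of $\mathfrak M$, we have $\sum_iM_{ji}G_i\in\epsilon_j\cA$ with $\epsilon_j\in\dot{\mathfrak m}$. Fix $r\gg0$ such that $2r\le v(\epsilon_j)$ and $2r\le v(G_i(\phi))$ for all $i,j$. Then
\begin{equation}\label{inM}
\pi^{-r}\sum_iM_{ji}G_i\in\mathfrak M.
\end{equation}

Now let $P\ne0$ have order at most $k$, where $k\ge k_0$. We may assume that its coefficients lie in $\dot\cO$ and not all in $\dot{\mathfrak m}$. Then its image lies outside $\mathfrak n_k^{\mu+1}$ for some $\mu$. Choose coordinates $Z$ among the derivatives of $Y$ so that $dQ,dZ$ form a basis. By the Jacobian criterion, $\cA_k/(Q)$ is a localization of an \'etale algebra over the Gauss valuation ring $\dot\cO[Z]_{\dot{\mathfrak m}\dot\cO[Z]}$, at a prime above the maximal ideal. It is therefore a valuation ring with the same value group as $\dot\cO$ \cite[Tag 0ASJ]{Stacks}. Thus every element of $\cA_k$ is congruent modulo $(Q)$ to an element of $\dot\cO$ times a unit. Iterating, we obtain
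\begin{equation}\label{expand}
P=\sum_{|\beta|\le\mu}b_\beta V_\beta Q^\beta+\sum_{|\beta|=\mu+1}V_\beta Q^\beta,\qquad b_\beta\in\dot\cO,\quad V_\beta\in\cA_k,
\end{equation}
where the $V_\beta$ in the first sum are units. By the choice of $\mu$, some $b_\beta$ is not in $\dot{\mathfrak m}$.

It remains to choose (\ref{subst}). If $\Delta=0$, take $a=0$ and $\eta=0$, so that $\cB=\cA$. If $\Delta\ne0$, take $\eta\in\Delta$ large and $a$ with $v(\phi-a)>\eta$. For each of finitely many $V\in\cA$, Taylor's formula gives
$$
V(a+\pi^\eta Y')\in V(a)+\pi^\eta\,dV(a)(Y')+\pi^{2\eta-\vartheta}\cB,
$$
with $\vartheta\in\Delta$ independent of $\eta$. Moreover, $V(a)-V(\phi)$ and $dV(a)-dV(\phi)$ have valuation at least $\eta-\vartheta$. So for large $\eta$ we have $V\in\cB$ whenever $v(V(\phi))\ge0$. Since $v(dG_i(\phi))\ge0$, Taylor's formula at $\phi$ also gives $v(G_i(a))>\eta$. Hence $\pi^{-\eta}G_i\in\cB$, and its differential has residue $\bar\ell_i$. Together with (\ref{inM}), this proves (A).

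Each $V_\beta$ in (\ref{expand}) is $\pi^{\vartheta}U_\beta$ for some $\vartheta\in\Delta$ and $U_\beta\in\cB$, and $U_\beta$ can be taken to be a unit if $|\beta|\le\mu$. Write (\ref{expand}) in powers of $\pi^{-r}Q$. Some coefficient in the first sum then has valuation at most $\mu r$ modulo $\Delta$, while those in the second have valuation $\gg\mu r$. This proves (B).

\medskip
\noindent{\bf Case (ii). $\cD$ has no largest coset modulo $\Delta$.}

Put $\mathsf E=\dot\cO/\dot{\mathfrak m}$. Consider the linear forms $\ell$ over $\dot\cO$ for which $v(\ell(\phi)-c)\notin\cD$ for some $c\in K'$; the value $\infty$ is allowed. They form a module over the differential operators with coefficients in $\dot\cO$. By (\ref{thin}), this module contains all forms with coefficients in $\dot{\mathfrak m}$. Let $\cJ$ be its image in $\cL_{\mathsf E}$. Apply Lemma \ref{linear}, and lift the resulting $\ell_i$ and $M_{ji}$ to $\cO_{K'}$ without increasing their orders. Put $G_i=\ell_i-c_i$, where $v(G_i(\phi))\notin\cD$.

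The forms $\ell'_j=\sum_iM_{ji}\ell_i$ have valuation $\gg0$. By (\ref{thin}) there is an $\eta_0\in\cD$ with $v(\ell_j')+\eta_0\notin\cD$ for all $j$. Fix $r\notin\cD$ such that
$$
r\le v(G_i(\phi)),\qquad r\le v(\ell_j')+\eta_0\qquad\text{for all }i,j.
$$
Make any substitution (\ref{subst}) with $\eta\ge\eta_0$. Then $\pi^{-\eta}G_i$ is an affine function of $Y'$ over $\cO_{K'}$ with linear part $\ell_i$. The function $\sum_iM_{ji}G_i$ is affine with linear part $\pi^\eta\ell_j'(Y')$, which has valuation at least $r$. Its value at $\phi$ has valuation at least $r$, and hence so does its constant term. This proves (A).

For $k\ge k_0$, let $Q$ be the derivatives of the $G_i$ given by Lemma \ref{linear}(a). Complete $Q$ by coordinates $Z$ so that the residues of the linear parts form a basis in order at most $k$. Every polynomial of order at most $k$ is then of the form $\sum Q^\beta P_\beta(Z)$. So (B) is a consequence of the following claim, which shows that each nonzero $P_\beta$ is an element of $K'$ times a unit of $\cB$ when $\eta\in\cD$ is large.

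{\em Claim. Put $z=Z(\phi)$. If $0\ne H\in K'[Z]$, then $H(z)\ne0$, and there is an $\eta\in\cD$ such that}
$$
v(H^{(\beta)}(z))+|\beta|\eta\gg v(H(z))\quad\text{for all }\beta\ne0.
$$
Here $H^{(\beta)}$ denotes a partial derivative with respect to $Z$. We use induction on the degree, the case of constants being trivial. By induction $dH(z)\ne0$, and we may normalize so that $v(dH(z))=0$. The induction hypothesis, applied to the first partial derivatives, gives $\eta_1\in\cD$ and $\epsilon\gg0$ with
$$
v(H^{(\beta)}(z))+(|\beta|-1)\eta_1\ge\epsilon\qquad\text{for }|\beta|\ge2.
$$
By (\ref{thin}), choose $\eta_2\ge\eta_1$ in $\cD$ with $\eta_2+\epsilon\notin\cD$. Choose $a\in(K')^m$ with $v(\phi-a)\ge\eta_2$, and put $\ell=dH(Z(a))$. Then $v(\ell)=0$, and Taylor's formula gives
$$
v\big(H(z)-H(Z(a))-\ell(\phi-a)\big)\ge\eta_2+\epsilon.
$$
The form $\ell$ has coefficients in $K'$ and involves only $Z$, so its class is not in $\cJ$. Thus $H(Z(a))+\ell(\phi-a)$ has valuation in $\cD$, and therefore $v(H(z))\in\cD$. Since $\cD$ has no largest coset, there is an $\eta\ge\eta_1$ in $\cD$ with $\eta\gg v(H(z))$. This proves the claim, and the lemma.
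\end{proof}

\noindent{\em Proof of Theorem \ref{transfer}.}
For $\mathcal R\subset\Gamma$ put $K_{\mathcal R}=K_0\langle\phi+\pi^rg_r:r\in\mathcal R\rangle$. The union of a chain of good fields is good. By Zorn's lemma there is a maximal $\mathcal R$ for which $K'=K_{\mathcal R}$ is good. The set $\cD$ of Lemma \ref{step} contains $\mathcal R$. If $\cD\ne\Gamma$, that lemma gives an $r\notin\mathcal R$, and we may take $g=g_r$ in it. This contradicts maximality, so $\cD=\Gamma$.

Choose $a\in(K')^m$ so close to $\phi$ that $v(P_i(a)-P_i(\phi))>\gamma_i$ for all $i$. Let $\Sigma$ consist of the entries of $a$, the elements $\pi^{\pm\gamma_i}$, and the elements $\pi^{-\gamma_i}P_i(a)$. For a $\chi$-realization $\sigma$ of $\Sigma$, the tuple $y=\sigma(a)$ has all the required properties.
\hfill$\Box$

\section{Proof of the main results}\label{secproof}

Both theorems follow from one compactness statement. We identify a polynomial of degree at most $d$ with its vector of coefficients.

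\begin{prop}\label{compact}
There is a $\kappa=\kappa(N)$ with the following property. Let $S_\nu$ be a sequence of polynomials of degree at most $d$, with associated norms $\cN^\nu_\lambda(\rho)$, and let $\delta\in[0,1]$. Assume one of the following.

{\rm(a)} There are $\epsilon_\nu\to0$ such that $\limsup_{\lambda\to\infty}\lambda^{\delta+\epsilon_\nu}\cN_\lambda^\nu(\rho)=\infty$ for all $\nu$ and $\rho$.

{\rm(b)} $\delta$ is rational, and $\limsup_{\lambda\to\infty}\lambda^{\delta}(\log\lambda)^{-\kappa}\cN_\lambda^\nu(\rho)=\infty$ for all $\nu$ and $\rho$.

\noindent Then there are a rational $\delta'\le\delta$, with $\delta'<\delta$ in case {\rm(b)}, and a semialgebraic set $\mathcal Z$ defined over $\bQ$, such that $S_\nu\in\mathcal Z$ for infinitely many $\nu$, and every $S\in\mathcal Z$ has a Knapp family of exponent $\delta'$ in every $\cQ_\rho$.
\end{prop}

\begin{proof}
{\bf Step 1. The limit field.}
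Let ${}^*\bR$ be the ultrapower of $\bR$ along a nonprincipal ultrafilter on the indices $\nu$. A sequence written without its index denotes its class in ${}^*\bR$. Let $c_\nu$ be the coefficient vector of $S_\nu$, and put $\bk_0=\bQ(c)$. This field is countable. So we can choose $\rho_\nu$ tending to zero so fast that $1/\rho$ exceeds every element of $\bk_0$.

Next choose $\lambda_\nu$ and $|u_\nu|\le\rho_\nu$ so that the operator $T_\nu$ of Section \ref{secred} satisfies
$$
\|T_\nu\|\ge\lambda_\nu^{-\delta-\epsilon_\nu}\ \text{ in case (a)},\qquad
\|T_\nu\|\ge\lambda_\nu^{-\delta}L_\nu^{\kappa}\ \text{ in case (b)}.
$$
We take $\lambda_\nu$ so large that $\log L$ exceeds every element of $\bk_0$, and that Proposition \ref{box} applies for large $\nu$. It provides polynomial maps $\Theta_\nu=(\Phi,A,B,u_\nu)$ and cubes $I_\nu'$ with $|I_\nu'|\ge L_\nu^{-C'}$, where $C'=C'(N)$.

Put $C''=C'+3$. A polynomial $h$ of degree $D$ in one variable satisfies $|h'|\le L^{C''}|h|$ outside a set of measure $2D^2L^{-C''}$, as one sees from the partial fraction expansion of $h'/h$. Let $P$ be a differential polynomial with coefficients in $\bQ[c]$. Evaluate it on $\Theta_\nu$, using $c_\nu$ for $c$ and the derivations $L_\nu^{-C''}\partial/\partial t_l$. The result $h_\nu$ is a polynomial of degree $O_P(L_\nu)$. Hence
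$$
L_\nu^{-C''}|\partial h_\nu/\partial t_l|\le|h_\nu|\quad\text{for all }l
$$
outside a subset of $I_\nu'$ of relative measure $O_P(1/L_\nu)$. There are countably many $P$. So we can choose $t_\nu\in I_\nu'$ which, for each $P$, avoids this subset for all large $\nu$.

Replace $\Theta_\nu(t)$ by $\Theta_\nu(t_\nu+L_\nu^{-C''}t)$. Evaluation at $t=0$ defines a homomorphism $P\mapsto P(\phi)$ from $\bk_0\{Y\}$ to ${}^*\bR$, and $|(\partial_lP)(\phi)|\le|P(\phi)|$. Its kernel is therefore a differential ideal. The field $K$ generated by its image is a differential field in which $|\partial_lf|\le2|f|$.

Put $\Lambda=\lambda$ in case (a) and $\Lambda=L$ in case (b). The elements $x\in{}^*\bR$ with $|x|\le\Lambda^{1/j}$ for all positive integers $j$ form a convex valuation ring containing $\bk_0$. Let $v$ be its valuation and $\Gamma$ its value group. Then $K$ is a monotone field.

\medskip
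\noindent{\bf Step 2. The inequalities.}
Put $\gamma_0=v(1/\lambda)>0$. By Proposition \ref{box}, the tuple $\phi=(\Phi,A,B,u)$ satisfies
\begin{equation}\label{system}
\begin{gathered}
v(\Phi)\ge0,\qquad v(u)\ge0,\qquad v(\partial_lu)\ge\gamma_0,\qquad v(S(\Phi,u)-A-B)\ge\gamma_0,\\
v(J)=\gamma,\qquad v(\omega_X)=\gamma_X,\qquad v(\omega_Y)=\gamma_Y,\\
v(dA\wedge\omega_X)\ge\gamma+\gamma_0,\qquad v(dB\wedge\omega_Y)\ge\gamma+\gamma_0,
\end{gathered}
\end{equation}
where the second line defines $\gamma,\gamma_X,\gamma_Y\in\Gamma$. The rescaling in Step 1 costs only a power $L^C$. So for a suitable $\kappa=\kappa(N)$ we have
$$
|J|\ge L^{1-\kappa}\|T\|\,(|\omega_X||\omega_Y|)^{1/2}.
$$
Put $\gamma_*=\gamma-(\gamma_X+\gamma_Y)/2$. In case (b) we obtain $\gamma_*<\delta\gamma_0$. In case (a) we obtain $\gamma_*\le q\gamma_0$ for every rational $q\ge\delta$.

Apply Theorem \ref{transfer} to (\ref{system}), and let $\Gamma_0$ be the resulting finite set. Consider the maps $\chi$ that are positive on $\Gamma_0$ and satisfy $\chi(\gamma_0)=1$. By elimination in linear inequalities, the values $\chi(\gamma_*)$ are the rational points of an interval $\mathcal I$ with rational or infinite endpoints. By Gordan's theorem, for any finite set of positive elements of $\Gamma$ there is a $\bQ$-linear map to $\bQ$ that is positive on it. Apply this to $\Gamma_0$, $\gamma_0$ and, if it is nonzero, $q\gamma_0-\gamma_*$. We find that $\mathcal I$ has a rational point $\le q$ if $\gamma_*\le q\gamma_0$, and a rational point $<q$ if $\gamma_*<q\gamma_0$.

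If $\delta$ is rational, we take $q=\delta$. If $\delta$ is irrational, we conclude that $\inf\mathcal I\le\delta$. Then $\inf\mathcal I<\delta$, because $\inf\mathcal I$ is rational or $-\infty$. In all cases we can fix $\chi$ so that $\delta'=\chi(\gamma_*)$ is as stated in the proposition.

\medskip
\noindent{\bf Step 3. Real solutions.}
Theorem \ref{transfer} gives a solution of (\ref{system}) in $\bP(\bk)$, with each valuation replaced by its image under $\chi$. The constant terms $\Phi_0$ and $u_0$ of its components $\Phi$ and $u$ are the residues of the original $\Phi$ and $u$. By the choice of $\rho$, they are smaller in absolute value than every positive element of $\bk_0$. After truncation at a high order, we may assume that the solution consists of finite sums.

Let $R\subset\bk$ be the differential $\bQ$-algebra generated by $c$ and the coefficients of these sums. The inequalities say that certain elements of $R$ vanish. Let $h_0\in R$ be the leading coefficient of $J$, and take $k$ and $h$ from Lemma \ref{analytic}. Let $\mathcal Z$ be the set of real vectors $c'$ such that for every $\epsilon>0$ there is a homomorphism $\xi:R_k\to\bR$ with
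$$
\xi(c)=c',\qquad\xi(h)\ne0,\qquad|\xi(\Phi_0)|+|\xi(u_0)|<\epsilon.
$$
By the Tarski--Seidenberg theorem, $\mathcal Z$ is semialgebraic over $\bQ$. For each positive $\epsilon$ in the real closure of $\bk_0$, the inclusion $R_k\subset\bk$ solves these conditions with $c'=c$ in an ordered extension of $\bk_0$. By Tarski's transfer principle they are solvable in the real closure of $\bk_0$. So $c$ satisfies the formula defining $\mathcal Z$, and hence $c_\nu\in\mathcal Z$ for infinitely many $\nu$.

Finally, let $c'\in\mathcal Z$ and $\rho>0$. Choose $\xi$ with $\epsilon<\rho$. By Lemma \ref{analytic}, the coefficients of our finite sums become real-analytic functions near $t=0$. Put $\tau=1/\lambda$ and restrict to a small cube. Since $\partial_lu=O(\lambda^{-1})$, we may replace $u(t)$ by $u(0)$. We obtain a Knapp family in $\cQ_\rho$ for the phase with coefficients $c'$. It has $w=\chi(\gamma)$, $w_X=\chi(\gamma_X)$ and $w_Y=\chi(\gamma_Y)$, so its exponent is $\delta'$.
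\end{proof}

By Lemma \ref{lower}, every $S$ in the set $\mathcal Z$ of Proposition \ref{compact} satisfies
\begin{equation}\label{onZ}
\delta(S)\le\delta'.
\end{equation}

\noindent{\em Proof of Theorem \ref{main}.}
Put $\delta=\delta(S)$, and consider the constant sequence $S_\nu=S$. If $\delta<1$, then (a) holds with $\epsilon_\nu=1/\nu$. We get a rational $\delta'\le\delta$, and (\ref{onZ}) forces $\delta'=\delta$. Thus $\delta$ is rational, and there are Knapp families of exponent $\delta$ in every $\cQ_\rho$. Lemma \ref{lower} then gives (ii).

If $\delta=1$ and, say, $n_Y\le2$, test the operator on the characteristic function of a cube of side $c/\lambda$, with $c$ small. This gives $\cN_\lambda(\rho)\gtrsim\lambda^{-n_Y/2}\ge\lambda^{-1}$, which is (ii) in the remaining case.

Since $\delta$ is rational in all cases, (b) would give $\delta'<\delta$, contrary to (\ref{onZ}). Hence (b) fails for some $\rho_0$, and this is (i).
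\hfill$\Box$\vspace{2ex}

\noindent{\em Proof of Theorem \ref{finite}.}
Suppose that there are infinitely many values. Choose $S_\nu$ such that the numbers $\delta_\nu=\delta(S_\nu)<1$ are strictly monotone, with limit $\delta$. Then (a) holds with $\epsilon_\nu=|\delta_\nu-\delta|+1/\nu$. By (\ref{onZ}), there is a rational $\delta'\le\delta$ with $\delta_\nu\le\delta'$ for infinitely many $\nu$. So the sequence is increasing and $\delta=\delta'$ is rational. But now (b) holds, because $\delta_\nu<\delta$. We obtain $\delta'<\delta$ with $\delta_\nu\le\delta'$ for infinitely many $\nu$, a contradiction.

It remains to show that $\{S:\delta(S)\le\delta\}$ is semialgebraic for each $\delta\in[0,1)$. Enumerate its semialgebraic subsets defined over $\bQ$ as $\mathcal Z_1,\mathcal Z_2,\dots$. If no finite union of them is the whole set, choose $S_\nu$ outside $\mathcal Z_1\cup\dots\cup\mathcal Z_\nu$ with $\delta(S_\nu)\le\delta$. Then (a) holds. By (\ref{onZ}), the resulting set $\mathcal Z$ is one of the $\mathcal Z_j$. It contains $S_\nu$ for infinitely many $\nu$, which is impossible.
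\hfill$\Box$

\section{Sublevel sets and examples}\label{secex}

The same exponent governs the associated sublevel set estimates. Let $\mathcal K_\lambda(\rho)$ be the supremum of
$$
\frac{|\{(x,y)\in E\times F:\ |S(x,y,u)-a(x)-b(y)|\le\lambda^{-1}\}|}{(|E||F|)^{1/2}}
$$
over $|u|\le\rho$, all measurable rectangles $E\times F\subset\cQ_\rho$ of positive measure, and all measurable real functions $a,b$.

\begin{coro}
If $\delta=\delta(S)<1$ and $\rho\le\rho_0$, then for all large $\lambda$
$$
\lambda^{-\delta}\lesssim\mathcal K_\lambda(\rho)\lesssim\lambda^{-\delta}(\log\lambda)^\kappa.
$$
\end{coro}

\begin{proof}
The lower bound is (\ref{Wlow}) for a Knapp family of exponent $\delta$. The upper bound follows from (\ref{average}) and the estimate $\cN_\lambda(\rho_0)\lesssim\lambda^{-\delta}(\log\lambda)^\kappa$ obtained in the proof of Theorem \ref{main}.
\end{proof}

We close with three examples, all with $p=0$.

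The logarithm is needed in general. For $S=x_1x_2y$, the norm is comparable to $\lambda^{-1/2}(\log\lambda)^{1/2}$; see \cite{Tang,Xu}.

The extremal sets need not be rectangles. Let $S=(x_1-y_1+x_2y_2)^k$ with $k\ge2$. Taking $E\times F=\cQ_\rho$ and $a=b=0$ in (\ref{average}) shows that $\delta(S)\le1/k$. For fixed $x_2$ and $y_2$ the operator is a convolution, so van der Corput's lemma gives $\delta(S)=1/k$. By contrast, coordinate rectangles centered at the origin on which $S=O(\lambda^{-1})$ only show that $\delta_*(S)\le3/(2k)$.

Finally, the restriction to exponents at most one is inherent in the use of sublevel sets. By pigeonholing, $\mathcal K_\lambda(\rho)\gtrsim\lambda^{-1}$ for every phase, whereas $S=x\cdot y$ in $(n+n)$ dimensions has $\delta_*(S)=n/2$.

\end{document}
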